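\documentclass[a4paper,reqno]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\dd}{{\rm d}}
\newcommand{\ii}{{\rm i}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cS}{\mathcal{S}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\supp}{\operatorname{supp}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\begin{document}

\title[Sharp lower bounds on the number of resonances]{Sharp lower bounds on the number of resonances of Dirac operators and applications}
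\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
In odd dimensions $d\geq3$, a compactly supported potential or an obstacle has $O(r^d)$ resonances of modulus at most $r$. We prove the matching lower bound for massless Dirac operators with possibly non-symmetric potentials whose Lorentz scalar part dominates. As applications of the method we obtain the same bound for Schr\"odinger operators and damped wave equations whose real coefficient has convex or star-shaped support and a monotone profile near its boundary, and for every smooth strictly star-shaped obstacle in $\R^3$. No symmetry or genericity is assumed.
\end{abstract}

\maketitle

\section{Introduction}

Complex eigenvalues and resonances are usually counted by applying Jensen's formula to the determinant of a Birman--Schwinger operator. For Dirac operators this was done e.g.\ in \cite{Cuenin,CS}. The method gives upper bounds. It does not show that the eigenvalues it counts exist, and there is no min-max principle to produce them. Cuenin and Siegl \cite{CS} settle existence in one dimension at weak coupling, where the problem reduces to a matrix. In this paper we ask whether the upper bounds from Jensen's formula are attained by a given perturbation of arbitrary size.

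The best known instance of this question concerns resonances in odd dimensions $d\geq 3$. The number $N(r)$ of resonances of modulus at most $r$ is $O(r^d)$ for obstacles \cite{Melrose84} and for bounded, compactly supported potentials \cite{Zworski89b}. It is a long-standing conjecture that
\begin{equation}\label{goal}
N(r)\geq c\,r^d\qquad\text{for all large }r
\end{equation}
for every non-zero real potential, and the same question is open for obstacles; see the survey \cite{Zworski17}. Complex potentials may have no resonances at all \cite{Christiansen06}.

The bound \eqref{goal} is known for balls and for classes of radial potentials \cite{Stefanov06,Zworski89a}, and for some trapping obstacles \cite{Stefanov99}. The exponent $d$ is also attained by generic potentials \cite{Christiansen05,CH05,DV}, but these results do not say which potentials are generic. For a given non-radial potential of one sign, or a given non-trapping obstacle other than a ball, the best lower bound we are aware of is $c\,r^{d-1}$, by Lax and Phillips \cite{LP} and Vasy \cite{Vasy}. In even dimensions the order of growth $d$ was obtained for potentials of one sign and for obstacles in \cite{Christiansen15,Christiansen17}.

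Our main results establish \eqref{goal} in the following cases. The first is the massless Dirac operator with a matrix potential whose Lorentz scalar part dominates (Theorem~\ref{thm:Dirac}). Here the support may have any shape and the potential need not be symmetric. The second is the Schr\"odinger operator, and likewise the damped wave equation, with a real coefficient whose support is convex or star-shaped and which has a monotone profile of one sign near the boundary (Theorem~\ref{thm:scalar}). In the interior it may be any bounded real function. The indicator function of a cube and non-radial smooth bump functions are examples. The third is the Dirichlet problem outside any smooth strictly star-shaped obstacle in $\R^3$, and more generally in dimensions $d\equiv3\pmod 4$ (Theorem~\ref{thm:obstacle}).

The proofs rest on a lower bound for a determinant on one ray of the non-physical half-plane. That such a bound forces many zeros is the idea behind \cite{Christiansen05,Christiansen15,CH10}; we use it in a local form which gives \eqref{goal} for all large $r$. For the scalar problems, the determinant on this ray is $\prod_j(1+\mu_j)$ with real $\mu_j$ of both signs, and about $r^{d-1}$ of them are exponentially large. This structure was found in \cite{LP}. In even dimensions the $\mu_j$ come with a factor $\ii$, so that no factor of the product is small \cite{CH10}. In odd dimensions the factors with $\mu_j$ close to $-1$ might cancel the large ones, and this is the obstacle we have to remove. For the Dirac operator we show that the Birman--Schwinger operator is built from a skew-adjoint kernel, so that the cancellation does not occur. For the scalar problems we prove that every $|\mu_j|$ grows along the ray at an exponential rate. It then stays close to $1$ only briefly, and the small factors are negligible on average. The monotonicity for star-shaped obstacles goes back to \cite{LP}, where it serves to count the purely imaginary resonances.

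We do not prove the conjecture in full. Our argument leaves out real Schr\"odinger potentials with arbitrary support, obstacles that are not star-shaped or lie in dimensions $d\equiv1\pmod4$, and massive Dirac operators.

The paper is organized as follows. In Section~\ref{sec:Dirac} we state the result for Dirac operators, estimate the on-shell part of the free resolvent (Subsection~\ref{subsec:onshell}), derive a general criterion for \eqref{goal} (Subsection~\ref{subsec:criterion}) and verify it (Subsection~\ref{subsec:proof}). Section~\ref{sec:appl} treats monotone families (Subsection~\ref{subsec:monotone}), Schr\"odinger operators and damped waves (Subsection~\ref{subsec:scalar}) and obstacles (Subsection~\ref{subsec:obstacle}).

\section{Dirac operator in odd dimensions}\label{sec:Dirac}

Throughout, $d\geq3$ is odd and $\Sph$ is the unit sphere in $\R^d$. Positive constants $c,C$ may depend on the perturbation, but not on the parameters $r,z,\sigma,j$. Inner products are antilinear in the first entry. We write $s_j(X)$ for the singular values of a compact operator and $\|X\|_1$ for its trace norm.

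For $\Re z>0$, the operator $G(z)=(-\Delta+z^2)^{-1}$ is the convolution with
\begin{equation}\label{G.ker}
G(x;z)=|x|^{2-d}\,p(z|x|)\,e^{-z|x|},
\end{equation}
where $p$ is a real polynomial. We use \eqref{G.ker} to define $G(z)$ on compactly supported functions for all $z\in\C$. Stone's formula reads
\begin{equation}\label{Stone}
G(x;-z)-G(x;z)=c_d\,z^{d-2}\int_{\Sph}e^{z\omega\cdot x}\,\dd\omega,\qquad c_d=\frac{(-1)^{(d-3)/2}}{2(2\pi)^{d-1}},
\end{equation}
see \cite[Sec.~3.1]{DZ}, where the spectral parameter is $\lambda=\ii z$.

All Birman--Schwinger operators in this paper have the form
\begin{equation}\label{K.def}
K(z)=u\,P(z,-\ii\nabla)\,G(z)\,w .
\end{equation}
Here $u,w$ are bounded, compactly supported matrix functions and $P(z,\xi)$ is a matrix polynomial of total degree at most one. The family $K$ is entire and takes values in the compact operators, and $\|K(z)\|<1$ if $\Re z$ is large. The points where $I+K(z)$ is not invertible are the poles of the continued perturbed resolvent. We call them resonances, including those with $\Re z>0$, which are eigenvalues. The multiplicity of a resonance $z_0$ is
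\[
\frac1{2\pi\ii}\Tr\oint_{z_0}K'(z)(I+K(z))^{-1}\,\dd z,
\]
see \cite[App.~C]{DZ}; for Schr\"odinger operators and $z_0\neq0$ this is the usual multiplicity. The total multiplicity in $|z|\leq r$ is denoted by $N(r)$.

The free massless Dirac operator in $L^2(\R^d;\C^n)$ is
\[
H=-\ii\,\alpha\cdot\nabla,
\]
where $\alpha_1,\dots,\alpha_d,\beta$ are anticommuting Hermitian matrices with square $I$. We perturb it by a bounded, compactly supported $V:\R^d\to\C^{n\times n}$. Put $A(z)=\beta(H-\ii z)$. Then $A(z)^2=\Delta-z^2$ and
\[
H+V-\ii z=\beta\,(A(z)+\beta V),\qquad A(z)^{-1}=-A(z)G(z),\quad \Re z>0 .
\]
Writing $\beta V=w^2U$ with $w(x)=\|V(x)\|^{1/2}$ and $\|U(x)\|=1$, we arrive at the Birman--Schwinger operator
\begin{equation}\label{K.Dirac}
K(z)=-Uw\,A(z)G(z)\,w .
\end{equation}
For a matrix $X$, let $\Re X=(X+X^*)/2$.

\begin{theorem}\label{thm:Dirac}
Let $V$ be bounded and compactly supported, and let $\|V(x)\|$ be bounded below by a positive constant on some ball. Assume that, for some $\delta>0$ and one choice of the sign,
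\begin{equation}\label{V.cond}
\pm\Re(\beta V(x))\geq\delta\,\|V(x)\|\quad\text{for a.e. }x\in\R^d .
\end{equation}
Then the resonances of $H+V$ satisfy $c\,r^d\leq N(r)\leq C\,r^d$ for all sufficiently large~$r$.
\end{theorem}

\begin{remark}
\begin{enumerate}[\upshape i)]
\item The theorem applies to $V=S\beta$ for every non-zero continuous $S$ of one sign with compact support. Here $H+V$ is self-adjoint. One may add real electric and magnetic potentials $V_0+\alpha\cdot a$ with $|V_0|\leq\theta|S|$, $\theta<1$, and $|a|\leq C|S|$. One may also let $S$ take values in a sector $|\arg S|\leq\theta<\pi/2$.
\item The statement fails for $\delta=0$. Indeed, for real $\chi\in C_c^\infty(\R^d)$, the potential $V=\alpha\cdot\nabla\chi$ satisfies $\Re(\beta V)=0$, and $H+V=e^{-\ii\chi}He^{\ii\chi}$ has no resonances.
\end{enumerate}
\end{remark}

\subsection{The on-shell part of the resolvent}\label{subsec:onshell}

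For $g\in L^2(\Sph)$ define
\[
(E(z)g)(x)=\int_{\Sph}e^{z\omega\cdot x}g(\omega)\,\dd\omega,\qquad (Jg)(\omega)=g(-\omega).
\]
For $\sigma>0$, formula \eqref{Stone} becomes
\begin{equation}\label{Stone.op}
G(-\sigma)-G(\sigma)=c_d\,\sigma^{d-2}E(\sigma)JE(\sigma)^* .
\end{equation}
If $X$ is compact and self-adjoint, $\mu_j^\pm(X)$ denotes the positive eigenvalues of $\pm X$ in non-increasing order, continued by zeros. By the min-max principle,
\begin{equation}\label{minmax}
\mu_j^\pm(YXY^*)\leq\|Y\|^2\,\mu_j^\pm(X)
\end{equation}
for every bounded $Y$. The two estimates below are classical, cf.\ \cite{LP,Zworski89b}; we include the short proofs.

\begin{lemma}\label{lem:onshell}
Let $B\subset\R^d$ be a ball.
\begin{enumerate}[\upshape i)]
\item For all $z\in\C$, the numbers $s_j=s_j(\one_BE(z))$ satisfy
\begin{equation}\label{sj}
s_j\leq C\exp\big(C|z|-c\,j^{1/(d-1)}\big),\qquad j\geq1 .
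\end{equation}
\item For all sufficiently large $\sigma$ and both signs,
\[
\mu_j^\pm\big(\one_BE(\sigma)JE(\sigma)^*\one_B\big)\geq e^{c\sigma},\qquad 1\leq j\leq c\,\sigma^{d-1}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
i) Replace $e^{z\omega\cdot x}$ by its Taylor polynomial of degree $\ell$. Polynomials of degree $\ell$ restricted to $\Sph$ span a space of dimension at most $C\ell^{d-1}$, which bounds the rank of the resulting operator. The error has norm at most $Ce^{C|z|}(C|z|)^{\ell}/\ell!\leq Ce^{C'|z|-\ell}$.

ii) The kernel of the operator depends only on $x-y$, so we may assume that $B=\{|x|<R\}$. Let $Y$ be a normalized spherical harmonic of degree $\ell$. By the Funk--Hecke formula,
\[
(E(\sigma)Y)(x)=(2\pi)^{d/2}\,t^{1-d/2}I_\nu(t)\,Y(x/|x|),\qquad t=\sigma|x|,\quad \nu=\ell+\tfrac d2-1 .
\]
Hence an orthonormal basis of harmonics yields the eigenvalues $(-1)^\ell\|E(\sigma)Y\|_{L^2(B)}^2$. Let $R/2<|x|<R$ and $\nu\leq\sigma R/40$. With $k=\lfloor t/4\rfloor$ we have $k+\nu\leq 3t/10$. Keeping one term of the power series of the Bessel function, we get for large $\sigma$
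\[
I_\nu(t)\geq\frac{(t/2)^{2k+\nu}}{k!\,\Gamma(k+\nu+1)}\geq\Big(\frac53\Big)^{2k+\nu}\geq e^{c\sigma}.
\]
There are at least $c\,\sigma^{d-1}$ such harmonics of each parity.
\end{proof}

Splitting the sums at $j=C(1+|z|)^{d-1}$ with a large $C$, we see that every sequence $s_j\geq 0$ obeying a bound of the form \eqref{sj} satisfies
\begin{equation}\label{sums}
\sum_j\log(1+s_j)\leq C(1+|z|)^d,\qquad \sum_j\min\{1,s_j\}\leq C(1+|z|)^{d-1}.
\end{equation}

\subsection{A criterion for the lower bound}\label{subsec:criterion}

Let $K$ be any family of the form \eqref{K.def}. For $\Re z\neq0$ we split
\begin{equation}\label{split}
K(z)=L(z)+Q(z),\qquad L(z)=u\,P(z,-\ii\nabla)\,(-\Delta+z^2)^{-1}w,
\end{equation}
where the inverse is taken in $L^2$. Thus $Q(z)=0$ for $\Re z>0$. For $\Re z<0$, the operator $Q(z)$ has by \eqref{Stone} the kernel
\[
c_d\,(-z)^{d-2}\,u(x)\int_{\Sph}P(z,-\ii z\omega)\,e^{z\omega\cdot(x-y)}\,\dd\omega\;w(y).
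\]
By Lemma~\ref{lem:onshell}, its singular values obey a bound of the form \eqref{sj}. Factorizing $|\xi|^2+z^2=(|\xi|+\ii z)(|\xi|-\ii z)$, we obtain
\begin{equation}\label{symbol}
\frac{\|P(z,\xi)\|}{\big||\xi|^2+z^2\big|}\leq\frac{C(1+|\xi|+|z|)}{(|\xi|+|z|)\big(\big||\xi|-|\Im z|\big|+|\Re z|\big)} .
\end{equation}
In particular, $\|L(z)\|\leq C/|\Re z|$ for $|z|\geq1$. For large $\sigma>0$ we can therefore define
\begin{equation}\label{D.def}
\cD(\sigma)=\det\big(I+(I+L(-\sigma))^{-1}Q(-\sigma)\big).
\end{equation}

\begin{proposition}\label{prop:criterion}
For every $K$ as in \eqref{K.def} we have $N(r)\leq Cr^d$ for $r\geq1$. If
\begin{equation}\label{crit}
\sup_{r\leq\sigma\leq2r}\log|\cD(\sigma)|\geq c\,r^d
\end{equation}
for all sufficiently large $r$, then $N(r)\geq c'r^d$ for all sufficiently large $r$.
\end{proposition}

\begin{proof}
We first construct a determinant in the disc $|z|<4r$, with $r$ large. Write $L=L_r+X_r$, where $L_r$ and $X_r$ are obtained by restricting the Fourier multiplier in \eqref{split} to $|\xi|>8r$ and to $|\xi|\leq8r$, respectively. The operator $L_r(z)$ is holomorphic in the whole disc, and $\|L_r(z)\|\leq C/r\leq1/2$ by \eqref{symbol}. The operator $X_r(z)$ is an integral over $\xi$ of operators of bounded rank. Hence \eqref{symbol} gives, for $\Re z\neq0$,
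\begin{equation}\label{X.est}
\|X_r(z)\|_1\leq Cr^{d-1}\int_0^{8r}\frac{\dd t}{|t-|\Im z||+|\Re z|}\leq Cr^{d-1}\log\Big(2+\frac r{|\Re z|}\Big).
\end{equation}
The function $K-L_r$ is holomorphic in the disc and equals $X_r+Q$ off the imaginary axis, so its trace norm is locally integrable. By the mean value property it is holomorphic with values in the trace class. Consequently,
\[
f_r(z)=\det\big(I+(I+L_r(z))^{-1}(K(z)-L_r(z))\big)
\]
is holomorphic for $|z|<4r$. Its zeros are the resonances, with the correct multiplicities, because $I+L_r(z)$ is invertible.

The inequalities of Weyl and Ky Fan \cite[Ch.~1]{Simon}, together with \eqref{sums} and \eqref{X.est}, yield
\[
\log|f_r(z)|\leq Cr^{d-1}\log\Big(2+\frac r{|\Re z|}\Big)+Cr^d .
\]
Averaging over discs of radius $r/2$, we conclude that
\begin{equation}\label{f.upper}
\log|f_r(z)|\leq Cr^d,\qquad|z|<3r .
\end{equation}
If $|\Re z|\geq r/2$, then $\|L(z)\|\leq1/2$ and $\|X_r(z)\|_1\leq Cr^{d-1}$. Hence both $\det(I+(I+L_r)^{-1}X_r)$ and its reciprocal $\det(I-(I+L)^{-1}X_r)$ are bounded by $\exp(Cr^{d-1})$. Since determinants are multiplicative, it follows that
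\begin{align}
\log|f_r(z)|&=O(r^{d-1}), && |z|<3r,\ \Re z\geq r/2,\label{f.right}\\
\log|f_r(-\sigma)|&=\log|\cD(\sigma)|+O(r^{d-1}), && r\leq\sigma\leq2r .\label{f.left}
\end{align}
Jensen's formula in the disc $|z-r|\leq7r/4$, combined with \eqref{f.upper} and \eqref{f.right}, gives $N(r/2)\leq Cr^d$.

Now assume \eqref{crit}, and suppose that $N(3r)=o(r^d)$ along a sequence $r\to\infty$. The functions
\[
v_r(\zeta)=r^{-d}\log|f_r(r\zeta)|,\qquad|\zeta|<3,
\]
are subharmonic and uniformly bounded from above. They tend to zero uniformly on $\Re\zeta\geq1/2$. By the compactness theorem for subharmonic functions \cite[Thm.~4.1.9]{Hormander}, a subsequence converges in $L^1_{\rm loc}$ to a subharmonic function $v$, and $\limsup\sup_Fv_r\leq\sup_Fv$ for every compact set $F$ in the disc. The total mass of $\Delta v_r$ is at most $2\pi r^{-d}N(3r)$, which tends to zero. Thus $v$ is harmonic. It vanishes on an open set, so $v=0$. For $F=[-2,-1]$ this contradicts \eqref{crit} and \eqref{f.left}. Therefore $\liminf_{r\to\infty}r^{-d}N(3r)>0$.
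\end{proof}

\subsection{Absence of cancellation for the Dirac operator}\label{subsec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:Dirac}]
We treat the upper sign in \eqref{V.cond}; the other case is the same. Setting $U=I$ where $V=0$, we have $\|U\|\leq1$ and $\Re U\geq\delta$. It follows that $\|U^{-1}\|\leq1/\delta$ and $\Re U^{-1}\geq\delta$.

Let $\sigma$ be large. The convolution kernel of $A(-\sigma)G(-\sigma)$ is
\[
k(x)=-\ii\,\beta\alpha\cdot\nabla G(x;-\sigma)+\ii\sigma\beta\,G(x;-\sigma).
\]
The function $G(\cdot\,;-\sigma)$ is real and even, and $(\beta\alpha_j)^*=-\beta\alpha_j$. Hence $k(-x)^*=-k(x)$, and $wA(-\sigma)G(-\sigma)w$ is a bounded skew-adjoint operator. In the factorization
\[
I+K(-\sigma)=U\big(U^{-1}-wA(-\sigma)G(-\sigma)w\big),
\]
the second factor thus has real part at least $\delta$. This shows that $\|(I+K(-\sigma))^{-1}\|\leq\delta^{-2}$, although $K(-\sigma)$ is exponentially large. Put $Y=(I+L(-\sigma))^{-1}Q(-\sigma)$. Then $\cD(\sigma)=\det(I+Y)$ and
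\begin{equation}\label{Y.inv}
\|(I+Y)^{-1}\|=\|(I+K(-\sigma))^{-1}(I+L(-\sigma))\|\leq2\delta^{-2}.
\end{equation}

The number $|\det(I+Y)|$ is the product of the eigenvalues of $|I+Y|$. By the min-max principle, the $j$-th largest of them is at least $s_j(Y)-1$ whenever $s_j(Y)>2$. By the same principle and \eqref{Y.inv}, the $j$-th smallest of those below $1$ is at least $\max\{\delta^2/2,1-s_j(Y)\}$. Therefore
\begin{equation}\label{det.lower}
\log|\cD(\sigma)|\geq\sum_{s_j(Y)>2}\log(s_j(Y)-1)-C\sum_j\min\{1,s_j(Y)\}.
\end{equation}
The second sum is $O(\sigma^{d-1})$ by \eqref{sums}.

To estimate the first sum, choose a unit vector $e\in\C^n$ with $\beta e=e$. Anticommutation gives $\langle e,\beta\alpha_je\rangle=0$, so the compression of $A(-\sigma)$ to $L^2(\R^d)\otimes e$ is $\ii\sigma$. By \eqref{Stone.op} and \eqref{K.Dirac}, the compression of $U^{-1}Q(-\sigma)$ to this subspace equals
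\[
-\ii\,c_d\,\sigma^{d-1}\,wE(\sigma)JE(\sigma)^*w .
\]
Since $w$ is bounded below on a ball $B$, we obtain $s_j(Y)\geq c\,s_j(\one_BE(\sigma)JE(\sigma)^*\one_B)$. By Lemma~\ref{lem:onshell}, the first sum in \eqref{det.lower} is at least $c\,\sigma^d$. Thus \eqref{crit} holds, and Proposition~\ref{prop:criterion} completes the proof.
\end{proof}

\section{Applications}\label{sec:appl}

\subsection{Monotone families}\label{subsec:monotone}

For the scalar problems below no bound like \eqref{Y.inv} can hold, because $\cD$ has infinitely many real zeros. The following lemma takes its place.

\begin{lemma}\label{lem:monotone}
Let $M(\sigma)$, $\sigma\geq\sigma_0$, be bounded self-adjoint operators in $L^2(\Sph)$, and let $B,B'$ be balls. Assume that for every $g\in L^2(\Sph)$ the function $m(\sigma)=\langle g,M(\sigma)g\rangle$ is continuously differentiable and satisfies, with constants independent of $g$,
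\begin{gather}
c\,\|E(\sigma)g\|^2_{L^2(B)}\leq m(\sigma)\leq C\sigma^C\|E(\sigma)g\|^2_{L^2(B')},\label{m.size}\\
m'(\sigma)\geq c\,m(\sigma).\label{m.growth}
\end{gather}
Then, for both signs and all sufficiently large $r$,
\[
\frac1r\int_r^{2r}\log|\det(I\pm JM(\sigma))|\,\dd\sigma\geq c'\,r^d .
\]
\end{lemma}

\begin{proof}
By \eqref{m.size} and Lemma~\ref{lem:onshell}, $M(\sigma)$ is non-negative and its singular values obey a bound of the form \eqref{sj}. The same bound holds for $\mu_j^\pm(\sigma):=\mu_j^\pm(M^{1/2}JM^{1/2})$, where $M=M(\sigma)$. We consider
\[
\det(I+JM(\sigma))=\prod_j\big(1+\mu_j^+(\sigma)\big)\prod_j\big(1-\mu_j^-(\sigma)\big);
\]
for the other sign, exchange $\mu_j^+$ and $\mu_j^-$.

If $\|Z_1g\|\leq\|Z_2g\|$ for all $g$, then $Z_1=YZ_2$ with a contraction $Y$. By \eqref{minmax}, this implies $\mu_j^\pm(Z_1JZ_1^*)\leq\mu_j^\pm(Z_2JZ_2^*)$. We use this comparison twice. First, the lower bound in \eqref{m.size} and Lemma~\ref{lem:onshell} give
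\begin{equation}\label{plus}
\sum_j\log\big(1+\mu_j^+(\sigma)\big)\geq c\,\sigma^d
\end{equation}
for large $\sigma$. Second, \eqref{m.growth} gives $M(\sigma')\geq e^{c(\sigma'-\sigma)}M(\sigma)$ for $\sigma'\geq\sigma$, and hence
\[
\mu_j^-(\sigma')\geq e^{c(\sigma'-\sigma)}\mu_j^-(\sigma).
\]
Thus the image of Lebesgue measure under $\sigma\mapsto\tau=\log\mu_j^-(\sigma)$, on the set where $\mu_j^->0$, has density at most $1/c$. Writing $\log_-t=\max\{-\log t,0\}$, we get
\[
\int_r^{2r}\log_-|1-\mu_j^-(\sigma)|\,\dd\sigma\leq\frac1c\int_{-\infty}^{\log\mu_j^-(2r)}\log_-|1-e^\tau|\,\dd\tau\leq C\min\{1,\mu_j^-(2r)\}.
\]
By \eqref{sums}, the sum of these integrals over $j$ is $O(r^{d-1})$. The integral of \eqref{plus} over $[r,2r]$ is at least $c\,r^{d+1}$, and the claim follows.
\end{proof}

\subsection{Schr\"odinger operators and the damped wave equation}\label{subsec:scalar}

For a real, bounded, compactly supported $V$ we consider
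\begin{equation}\label{T.def}
-\Delta+z^2+z^kV,\qquad k\in\{0,1\}.
\end{equation}
For $k=0$ this is the Schr\"odinger operator $-\Delta+V$ at the energy $-z^2$. For $k=1$ and $V=2a$ it describes the solutions $e^{zt}\psi(x)$ of the damped wave equation
\[
u_{tt}+2a(x)u_t=\Delta u .
\]
The Birman--Schwinger operator $K(z)=z^k\sgn(V)|V|^{1/2}G(z)|V|^{1/2}$ has the form~\eqref{K.def}.

Let $\Omega\ni0$ be a bounded domain which is either convex, or has a $C^2$ boundary and is strictly star-shaped. The latter means that $x\cdot\nu(x)>0$ on $\partial\Omega$, where $\nu$ is the outer unit normal. Let $\phi(x)=\inf\{t>0:x\in t\Omega\}$, so that $\Omega=\{\phi<1\}$. We assume that
\begin{equation}\label{V.scalar}
V=\pm\big(v\,f(\phi)+V_1\big),
\end{equation}
where
\begin{itemize}
\item $v$ is Lipschitz and positive on $\overline\Omega$;
\item $f$ is bounded and non-increasing, positive on $[0,1)$ and zero on $[1,\infty)$;
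\item $V_1$ is real and bounded, and $\supp V_1$ is a compact subset of $\Omega$.
\end{itemize}

\begin{theorem}\label{thm:scalar}
Let $V$ be as in \eqref{V.scalar} and $k\in\{0,1\}$. Then the resonances of \eqref{T.def} satisfy $c\,r^d\leq N(r)\leq C\,r^d$ for all sufficiently large $r$.
\end{theorem}

\begin{remark}
\begin{enumerate}[\upshape i)]
\item Condition \eqref{V.scalar} restricts $V$ only near $\partial\Omega$. It holds for every real Lipschitz function on $\overline\Omega$ without zeros on $\partial\Omega$, extended by zero. For radial potentials with such a jump, the asymptotics of $N(r)$ were found in \cite{Zworski89a}.
\item The profile $f$ may vanish at $1$ arbitrarily fast. In particular, the theorem applies to non-radial potentials in $C_c^\infty(\R^d)$, including ones that change sign.
\end{enumerate}
\end{remark}

The reason for monotonicity is that solutions at large real $z$ are concentrated near the boundary.

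\begin{lemma}\label{lem:layer}
Let $V_*=vf(\phi)+V_1$ be as in \eqref{V.scalar} and let $\sigma$ be sufficiently large. Let $\psi\in H^2_{\rm loc}(\R^d)$ solve $(-\Delta+\sigma^2+W)\psi=0$ with a real $W$ such that $\|W\|_\infty\leq\sigma^2/2$. Then $\rho=|\psi|^2$ satisfies
\[
\int|V_*|\,\rho\leq2\int V_*\,\rho,\qquad\int V_*\;x\cdot\nabla\rho\geq c\,\sigma\int|V_*|\,\rho ,
\]
where $c$ and the threshold for $\sigma$ do not depend on $\psi$ and $W$.
\end{lemma}

\begin{proof}
By elliptic regularity, $\rho\in W^{2,p}_{\rm loc}$ for all $p<\infty$, and
\[
\Delta\rho=2|\nabla\psi|^2+2(\sigma^2+W)\rho\geq\sigma^2\rho .
\]
The function $\eta(t)=\int_{\phi<t}\rho=t^d\int_\Omega\rho(tx)\,\dd x$ is continuously differentiable. We claim that
\begin{equation}\label{eta}
\eta'(t)\geq c\,\sigma\,\eta(t),\qquad \tfrac12\leq t\leq1 .
\end{equation}
The function $\phi$ is Lipschitz, and $|\nabla\phi|\geq c$ a.e.\ because $x\cdot\nabla\phi=\phi$. It is either convex or $C^2$ away from the origin. In both cases, $\tilde\phi=\max\{\phi,1/4\}$ satisfies $\Delta\tilde\phi\geq-C$ in the sense of distributions. Let $\chi(s)=\max\{1-e^{-\sigma(t-s)},0\}$. Then $\chi'\leq0$ and
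\[
\chi''=\sigma\delta_t-\sigma^2e^{-\sigma(t-s)}\one_{s<t}.
\]
For a mollification of $\chi$ we have $\Delta\chi(\tilde\phi)\leq\chi''(\tilde\phi)|\nabla\tilde\phi|^2+C|\chi'(\tilde\phi)|$. We test $\Delta\rho\geq\sigma^2\rho$ with $\chi(\tilde\phi)$ and remove the mollification. With $\theta=e^{-\sigma(t-\tilde\phi)}$, this gives
\[
\int_{\phi<t}\Big(\sigma^2(1-\theta)+\theta\big(\sigma^2|\nabla\tilde\phi|^2-C\sigma\big)\Big)\rho\leq C\sigma\,\eta'(t).
\]
The bracket is at least $c\,\sigma^2$. Indeed, $|\nabla\tilde\phi|\geq c$ where $\phi>1/4$, and $\theta\leq e^{-\sigma/4}$ elsewhere. This proves \eqref{eta}.

Choose $1/2\leq t_1<t_2<t_3<1$ with $\supp V_1\subset\{\phi\leq t_1\}$. After moving part of $vf(\phi)$ into $V_1$, we may assume that $f$ is constant on $[0,t_1]$. Then $f(\phi)=\int\one_{\phi<t}\,\dd\kappa(t)$ a.e.\ for a finite measure $\kappa\geq0$ on $[t_1,1]$. Put
\[
\Theta=\int f(\phi)\rho=\int\eta(t)\,\dd\kappa(t).
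\]
For $t\in[t_1,1]$, integration by parts and \eqref{eta} give
\[
\int_{\phi<t}v\;x\cdot\nabla\rho=t\,\frac{\dd}{\dd t}\int_{\phi<t}v\rho-\int_{\phi<t}\rho\operatorname{div}(vx)\geq c\,\eta'(t)-C\eta(t)\geq c'\sigma\,\eta(t).
\]
Integrating with respect to $\kappa$, we find
\begin{equation}\label{main.part}
\int vf(\phi)\;x\cdot\nabla\rho\geq c\,\sigma\,\Theta,\qquad c\,\Theta\leq\int vf(\phi)\rho\leq C\Theta .
\end{equation}
It remains to estimate the terms with $V_1$. Since $\sigma^2+W\geq0$, Caccioppoli's inequality gives $\int_{\phi\leq t_1}|\nabla\psi|^2\leq C\eta(t_2)$ with $C$ independent of $\sigma$. Using \eqref{eta} and $\Theta\geq f(t_3)\eta(t_3)$, we obtain
\[
\int|V_1|\big(\rho+|x\cdot\nabla\rho|\big)\leq C\eta(t_2)\leq Ce^{-c\sigma}\eta(t_3)\leq Ce^{-c\sigma}\Theta .
\]
Together with \eqref{main.part} this proves both inequalities.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:scalar}]
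Let $\sigma$ be large, and abbreviate $G=G(\sigma)$, $E=E(\sigma)$. At $z=-\sigma$ the potential in \eqref{T.def} is
\[
W=(-\sigma)^kV=\epsilon\,\sigma^kV_*,
\]
where the sign $\epsilon\in\{\pm1\}$ is independent of $\sigma$. Since $\|W\|_\infty\|G\|\leq C/\sigma$, the operator
\[
T=W(I+GW)^{-1}=W-WGW+\dots
\]
is well defined and self-adjoint. By \eqref{Stone.op}, \eqref{D.def} and the cyclicity of the determinant,
\begin{equation}\label{D.M}
\cD(\sigma)=\det\big(I+\epsilon\sgn(c_d)\,JM(\sigma)\big),\qquad M(\sigma)=\epsilon\,|c_d|\,\sigma^{d-2}E^*TE .
\end{equation}
In view of Proposition~\ref{prop:criterion}, it suffices to verify the assumptions of Lemma~\ref{lem:monotone}.

Fix $g\in L^2(\Sph)$ and put $h=Eg$, $F=Th$ and $\psi=h-GF$. Then $F=W\psi$ and $(-\Delta+\sigma^2+W)\psi=0$. With $\rho=|\psi|^2$ we have
\begin{equation}\label{hTh}
\langle h,Th\rangle=\int W\rho+\langle F,GF\rangle,\qquad 0\leq\langle F,GF\rangle\leq\frac C\sigma\int|W|\rho .
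\end{equation}
By the first inequality of Lemma~\ref{lem:layer},
\begin{equation}\label{m.comp}
c\,\sigma^{d-2}\int|W|\rho\leq m(\sigma)\leq C\sigma^{d-2}\int|W|\rho .
\end{equation}
Moreover, $\||W|^{1/2}(h-\psi)\|\leq C\sigma^{-1}\||W|^{1/2}\psi\|$, so we may replace $\rho$ by $|h|^2$ in \eqref{m.comp}. As $|V|$ is bounded below on a ball in $\Omega\setminus\supp V_1$, this gives \eqref{m.size}.

To differentiate $m$, we use the scaling identities
\[
\sigma\partial_\sigma h=x\cdot\nabla h,\qquad\sigma\partial_\sigma W=kW,\qquad\sigma\partial_\sigma G(x;\sigma)=(d-2+x\cdot\nabla)G(x;\sigma).
\]
Since the kernel is real and even, the last one implies
\begin{equation}\label{dG}
\langle F,(\sigma\partial_\sigma G)F\rangle=(d-2)\langle F,GF\rangle+2\Re\langle F,x\cdot\nabla GF\rangle .
\end{equation}
From $\partial_\sigma T=-T(\partial_\sigma G)T+(I-TG)(\partial_\sigma W)(I-GT)$ we then obtain
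\begin{align*}
\sigma\partial_\sigma\langle h,Th\rangle&=2\Re\langle F,x\cdot\nabla h\rangle-\langle F,(\sigma\partial_\sigma G)F\rangle+k\int W\rho\\
&=\int W\,x\cdot\nabla\rho-(d-2)\langle F,GF\rangle+k\int W\rho .
\end{align*}
Adding $d-2$ times the identity in \eqref{hTh}, we arrive at
\[
\sigma\,m'(\sigma)=|c_d|\,\sigma^{d-2+k}\int V_*\big(x\cdot\nabla\rho+(d-2+k)\rho\big).
\]
By Lemma~\ref{lem:layer} and \eqref{m.comp}, the right-hand side is at least $c\,\sigma\,m(\sigma)$. This is \eqref{m.growth}.
\end{proof}

\subsection{Star-shaped obstacles}\label{subsec:obstacle}

Let $\Omega\subset\R^d$ be bounded, smooth and strictly star-shaped. We consider the Dirichlet Laplacian in $\R^d\setminus\overline\Omega$ and return to the customary parameter $\lambda=\ii z$. The resonances $\lambda_j$, repeated according to multiplicity, lie in $\Im\lambda<0$. Their counting function is again denoted by $N(r)$.

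\begin{theorem}\label{thm:obstacle}
Let $d\equiv3\pmod4$. For every smooth, bounded, strictly star-shaped obstacle in $\R^d$ we have $c\,r^d\leq N(r)\leq C\,r^d$ for all sufficiently large $r$.
\end{theorem}

Let $s(\lambda)$ be the determinant of the scattering matrix, normalized so that it is holomorphic for $\Im\lambda\geq0$. We use three known facts. The first is Melrose's bound $N(r)\leq C(1+r^d)$, see \cite{Melrose84}. The second is the factorization
\begin{equation}\label{factor}
s(\lambda)=e^{\ii q(\lambda)}\prod_j\frac{\mathcal E(\lambda/\overline{\lambda_j})}{\mathcal E(\lambda/\lambda_j)},\qquad\mathcal E(\zeta)=(1-\zeta)\exp\Big(\zeta+\dots+\frac{\zeta^d}d\Big),
\end{equation}
where $q$ is a polynomial of degree at most $d$, see \cite{PZ,Zworski97}. The third is the Weyl law for the scattering phase \cite{JK,Melrose88}: on the real axis $|s|=1$, and the continuous argument satisfies
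\begin{equation}\label{phase}
\arg s(\lambda)=-\gamma\lambda^d+o(\lambda^d),\quad\lambda\to+\infty,\qquad\gamma=(2\pi)^{1-d}\,|\{|\xi|<1\}|\,|\Omega|>0 .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:obstacle}]
For $\Re z>0$, let $\cS(z):H^{-1/2}(\partial\Omega)\to H^{1/2}(\partial\Omega)$ be the single layer operator with kernel $G(x-y;z)$. It is an isomorphism and depends holomorphically on $z$. The wave scattered from $e^{\ii\lambda\omega\cdot x}$ is the single layer potential with density $-\cS(-\ii\lambda)^{-1}e^{\ii\lambda\omega\cdot x}$. Its far field shows that the scattering matrix minus the identity has the kernel
\[
-\frac{\ii\,\lambda^{d-2}}{2(2\pi)^{d-1}}\int_{\partial\Omega}e^{-\ii\lambda\omega'\cdot x}\,\cS(-\ii\lambda)^{-1}e^{\ii\lambda\omega\cdot x}\,\dd S(x).
\]
At $\lambda=\ii\sigma$ we obtain the representation of \cite{LP},
\[
s(\ii\sigma)=\det\big(I+\sgn(c_d)JM(\sigma)\big),\q\mathord{}
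\]
where, with $h=E(\sigma)g$ and $F=\cS(\sigma)^{-1}(h|_{\partial\Omega})$,
\[
m(\sigma)=\langle g,M(\sigma)g\rangle=|c_d|\,\sigma^{d-2}\langle h,F\rangle_{\partial\Omega}.
\]

We verify the assumptions of Lemma~\ref{lem:monotone}. The single layer potential $GF$ equals $h$ in $\Omega$. It minimizes $\|\nabla\varphi\|^2+\sigma^2\|\varphi\|^2$ among all $\varphi\in H^1(\R^d)$ with this property, and the minimum is $\langle h,F\rangle_{\partial\Omega}$. This gives the lower bound in \eqref{m.size}. The upper bound follows by taking for $\varphi$ a cutoff of $h$ and using Caccioppoli's inequality.

Formula \eqref{dG} remains valid for the smooth surface density $F$, provided that $\nabla GF$ is understood as the mean of its interior and exterior traces. The function $\psi=h-GF$ vanishes in $\Omega$. By the jump relation, the exterior trace of $\nabla\psi$ is $F\nu$, so the mean of its two traces is $F\nu/2$. The computation in the proof of Theorem~\ref{thm:scalar}, with $T$ replaced by $\cS(\sigma)^{-1}$, now gives
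\[
\sigma\,m'(\sigma)=|c_d|\,\sigma^{d-2}\int_{\partial\Omega}(x\cdot\nu)\,|F|^2\,\dd S .
\]
By \eqref{G.ker} and Schur's test, $\|\cS(\sigma)\|\leq C/\sigma$ in $L^2(\partial\Omega)$. Hence $\langle h,F\rangle_{\partial\Omega}\leq C\sigma^{-1}\|F\|^2$. Since $x\cdot\nu\geq c$, we obtain \eqref{m.growth}. Lemma~\ref{lem:monotone} therefore yields
\begin{equation}\label{s.lower}
\sup_{r\leq\sigma\leq2r}\log|s(\ii\sigma)|\geq c\,r^d
\end{equation}
for all large $r$.

Suppose that $N(4r)=o(r^d)$ along a sequence $r\to\infty$. By \eqref{factor}, for $|\lambda|\leq3r$,
\[
s(\lambda)=s(0)\,e^{p_r(\lambda)+q_r(\lambda)}\prod_{|\lambda_j|\leq4r}\frac{1-\lambda/\overline{\lambda_j}}{1-\lambda/\lambda_j}.
\]
Here $p_r$ is a polynomial of degree at most $d$, the holomorphic function $q_r$ collects the factors with $|\lambda_j|>4r$, and $p_r(0)=q_r(0)=0$. By Melrose's bound,
\[
|q_r(\lambda)|\leq C\sum_{|\lambda_j|>4r}\big(r/|\lambda_j|\big)^{d+1}\leq Cr^d .
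\]
On the real axis each factor of the finite product is unimodular, and its argument varies by at most $2\pi$. Hence \eqref{phase} gives
\begin{equation}\label{pq}
p_r(\lambda)+q_r(\lambda)=-\ii\gamma\lambda^d+o(r^d)
\end{equation}
uniformly on $[0,3r]$. In particular, the polynomial $p_r$ is $O(r^d)$ on this interval, and hence in the disc $|\lambda|\leq3r$. By Vitali's theorem, applied in the variable $\lambda/r$, \eqref{pq} holds uniformly for $|\lambda|\leq2r$. The finite product has modulus at most one in the upper half-plane. Since $\ii^{d+1}=1$, we conclude that
\[
\log|s(\ii\sigma)|\leq-\gamma\sigma^d+o(r^d),\qquad r\leq\sigma\leq2r .
\]
This contradicts \eqref{s.lower}.
\end{proof}

\begin{remark}
The estimate \eqref{s.lower} holds in every odd dimension. For $d\equiv1\pmod4$, however, the volume term in the last step has the opposite sign. To finish the proof in that case, one would have to show that the growth rate of $\log|s(\ii\sigma)|$ exceeds $\gamma\sigma^d$.
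\end{remark}

{\footnotesize
\begin{thebibliography}{99}

\bibitem{Christiansen05}
T.~Christiansen, Several complex variables and the distribution of resonances in potential scattering, \emph{Comm. Math. Phys.} 259 (2005), 711--728.

\bibitem{Christiansen06}
T.~Christiansen, Schr\"odinger operators with complex-valued potentials and no resonances, \emph{Duke Math. J.} 133 (2006), 313--323.

\bibitem{Christiansen15}
T.~J.~Christiansen, Lower bounds for resonance counting functions for Schr\"odinger operators with fixed sign potentials in even dimensions, \emph{J. Spectr. Theory} 5 (2015).

\bibitem{Christiansen17}
T.~J.~Christiansen, Lower bounds for resonance counting functions for obstacle scattering in even dimensions, \emph{Amer. J. Math.} 139 (2017), 617--640.

\bibitem{CH05}
T.~Christiansen and P.~D.~Hislop, The resonance counting function for Schr\"odinger operators with generic potentials, \emph{Math. Res. Lett.} 12 (2005), 821--826.

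\bibitem{CH10}
T.~J.~Christiansen and P.~D.~Hislop, Maximal order of growth for the resonance counting functions for generic potentials in even dimensions, \emph{Indiana Univ. Math. J.} 59 (2010), 621--660.

\bibitem{Cuenin}
J.-C.~Cuenin, Eigenvalue bounds for Dirac and fractional Schr\"odinger operators with complex potentials, \emph{J. Funct. Anal.} 272 (2017), 2987--3018.

\bibitem{CS}
J.-C.~Cuenin and P.~Siegl, Eigenvalues of one-dimensional non-self-adjoint Dirac operators and applications, \emph{Lett. Math. Phys.} 108 (2018), 1757--1778.

\bibitem{DV}
T.-C.~Dinh and D.-V.~Vu, Asymptotic number of scattering resonances for generic Schr\"odinger operators, \emph{Comm. Math. Phys.} 326 (2014), 185--208.

\bibitem{DZ}
S.~Dyatlov and M.~Zworski, \emph{Mathematical Theory of Scattering Resonances}, Grad. Stud. Math. 200, Amer. Math. Soc., 2019.

\bibitem{Hormander}
L.~H\"ormander, \emph{The Analysis of Linear Partial Differential Operators I}, 2nd ed., Springer, 1990.

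\bibitem{JK}
A.~Jensen and T.~Kato, Asymptotic behavior of the scattering phase for exterior domains, \emph{Comm. Partial Differential Equations} 3 (1978), 1165--1195.

\bibitem{LP}
P.~D.~Lax and R.~S.~Phillips, Decaying modes for the wave equation in the exterior of an obstacle, \emph{Comm. Pure Appl. Math.} 22 (1969), 737--787.

\bibitem{Melrose84}
R.~B.~Melrose, Polynomial bound on the distribution of poles in scattering by an obstacle, \emph{Journ\'ees \'Equations aux D\'eriv\'ees Partielles}, Saint-Jean-de-Monts, 1984.

\bibitem{Melrose88}
R.~B.~Melrose, Weyl asymptotics for the phase in obstacle scattering, \emph{Comm. Partial Differential Equations} 13 (1988), 1431--1439.

\bibitem{PZ}
V.~Petkov and M.~Zworski, Breit--Wigner approximation and the distribution of resonances, \emph{Comm. Math. Phys.} 204 (1999), 329--351.

\bibitem{Simon}
B.~Simon, \emph{Trace Ideals and Their Applications}, 2nd ed., Amer. Math. Soc., 2005.

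\bibitem{Stefanov99}
P.~Stefanov, Quasimodes and resonances: sharp lower bounds, \emph{Duke Math. J.} 99 (1999), 75--92.

\bibitem{Stefanov06}
P.~Stefanov, Sharp upper bounds on the number of the scattering poles, \emph{J. Funct. Anal.} 231 (2006), 111--142.

\bibitem{Vasy}
A.~Vasy, Scattering poles for negative potentials, \emph{Comm. Partial Differential Equations} 22 (1997), 185--194.

\bibitem{Zworski89a}
M.~Zworski, Sharp polynomial bounds on the number of scattering poles of radial potentials, \emph{J. Funct. Anal.} 82 (1989), 370--403.

\bibitem{Zworski89b}
M.~Zworski, Sharp polynomial bounds on the number of scattering poles, \emph{Duke Math. J.} 59 (1989), 311--323.

\bibitem{Zworski97}
M.~Zworski, Poisson formulae for resonances, \emph{S\'eminaire \'Equations aux D\'eriv\'ees Partielles 1996--1997}, Exp.~XIII, \'Ecole Polytechnique, 1997.

\bibitem{Zworski17}
M.~Zworski, Mathematical study of scattering resonances, \emph{Bull. Math. Sci.} 7 (2017), 1--85.

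\end{thebibliography}
}

\end{document}
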